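\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{euscript}
\usepackage[all]{xy}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fthm}{Theorem}
\renewcommand{\thefthm}{\Alph{fthm}}
\newtheorem{fcor}[fthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
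\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sX}{\mathscr X}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gp}{\mathfrak p}
\newcommand{\g}{\mathfrak g}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\bI}{\mathbf I}
\newcommand{\bP}{\mathbf P}
\newcommand{\tbB}{\widetilde{\mathbf B}}
\newcommand{\bh}{\mathbf h}
\newcommand{\bmu}{{\boldsymbol\mu}}
\newcommand{\af}{\mathrm{af}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}

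\title{Chen--Haiman vanishing for loop groups and Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
To a curve with a line bundle and a periodic Dyck path at each of finitely many points, we attach a stack of parabolic $\SL(n)$-Higgs bundles. It is a global version of the vector bundles that define Catalan functions. We prove that dominant line bundles of positive level on this stack have no cohomology in positive degrees. This yields the Chen--Haiman vanishing for every root ideal of affine type $\mathsf A$, the positivity of the corresponding affine Kostka polynomials, and a Verlinde formula with Catalan insertions. We also show that the affine vanishing fails for the loop algebra of every other simple Lie algebra of rank at least three.
\end{abstract}

\section*{Introduction}

Broer~\cite{Bro93} proved in 1993 that dominant line bundles on the cotangent bundle of a flag variety $X$ have no higher cohomology, and he asked about its homogeneous subbundles~\cite{Bro94}. These subbundles $T^*_\Psi X$ are indexed by root ideals $\Psi$. In type $\mathsf A$, their Euler characteristics are the Catalan functions, a family containing the parabolic Hall--Littlewood polynomials and the $k$-Schur functions~\cite{BMPS}. The vanishing in this case was conjectured by Shimozono--Weyman~\cite{SW00} for parabolic ideals and by Chen--Haiman~\cite{Che10} in general. Kato~\cite{Kat} proved it by compactifying $T^*_\Psi X$ inside a product of affine Grassmannians (see also~\cite{Gra26}), and proposed to relate his construction to topological field theories.

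Broer's theorem has two well-known extensions. Its version for loop groups is due to Fishel--Grojnowski--Teleman~\cite[Theorem~E]{FGT} and Slofstra~\cite{Slo12}, and gives the positivity of affine Kostka--Foulkes polynomials. Its version for curves is the vanishing theorem on stacks of Higgs bundles in Teleman's appendix to~\cite{HL} and in Andersen--Gukov--Pei~\cite{AGP}, which underlies the equivariant Verlinde formula. These results concern the analogues of the cotangent bundle itself, and rest on Laplacian computations. To our knowledge, neither has been extended to general root ideals.

In this paper, we establish both extensions for all root ideals in type $\mathsf A$. The argument does not use~\cite{Kat}, whose vanishing theorem reappears as the part of our result in loop degree zero.

We need some notation. Let $G=\SL(n,\C)$. Let $C$ be a smooth connected projective curve of genus $g$, and let $S\subset C$ be a nonempty finite set. Let $\cB$ be the stack of rank $n$ bundles $E$ on $C$ with trivialized determinant and a complete flag at each $p\in S$. The flag at $p$ determines a periodic chain of lattices $\{E_{p,j}\}_{j\in\Z}$. A collection $\bmu=(\mu_p)_{p\in S}$ of affine weights of a common level determines a line bundle $\cL(\bmu)$ on $\cB$.

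A \emph{periodic Dyck path} is a nondecreasing map $h\colon\Z\to\Z$ with $h(j+n)=h(j)+n$. For a collection $\bh=(h_p)_{p\in S}$ of such paths, let $\cE_\bh$ be the sheaf of meromorphic endomorphisms $\phi$ of $E$ that are regular outside $S$ and satisfy
\[
\phi(E_{p,j})\subset E_{p,h_p(j)}\qquad(p\in S,\ j\in\Z).
\]
This is a vector bundle on $\cB\times C$, and so is its traceless part $\cE^\circ_\bh$. For a line bundle $M$ on $C$, let $\bE_\bh(M)$ and $\bE^\circ_\bh(M)$ be the derived direct images to $\cB$ of $\cE_\bh\otimes M$ and $\cE^\circ_\bh\otimes M$. The pairs $(E,\phi)$ with $\phi\in H^0(C,\cE_\bh\otimes M)$ form the derived stack $\Spec\Sym\bE_\bh(M)^\vee$. The groups in our main theorem are the graded pieces of the cohomology of $\cL(\bmu)$ on this stack and on its traceless version.

\begin{fthm}[$\doteq$ Theorem~\ref{thm:main}]\label{fthm:main}
Suppose that the weights $\mu_p$ are dominant of level $k>0$. Then, for every $C$, $\bh$, $M$, and $r\ge0$, we have
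\[
H^{>0}\bigl(\cB,\cL(\bmu)\otimes\Sym^r\bE_\bh(M)^\vee\bigr)=0=
H^{>0}\bigl(\cB,\cL(\bmu)\otimes\Sym^r\bE^\circ_\bh(M)^\vee\bigr).
\]
\end{fthm}

There is no condition on the genus or on $\deg M$. The Higgs fields may have poles of any order, and the weights may be singular.

For the local statement, let $\g$ be a simple Lie algebra, and let $\tbB$ be the Borel subgroup of its untwisted affine Kac--Moody group. A subset $\Psi$ of the set $\Delta^+_\af$ of positive affine roots is a \emph{root ideal} if $(\Psi+\Delta^+_\af)\cap\Delta^+_\af\subset\Psi$. Let $\gn(\Psi)$ be the product of the corresponding root spaces, and let $L(\la)$ be the integrable module of highest weight $\la$. We define
\begin{align*}
\sum_\beta P_\Psi(\beta;q)e^{-\beta}&:=\prod_{\alpha\in\Psi}(1-qe^{-\alpha})^{-\operatorname{mult}\alpha},\\
K^\Psi_{\la,\mu}(q)&:=\sum_{w\in W_\af}(-1)^{\ell(w)}P_\Psi\bigl(w(\la+\rho_\af)-(\mu+\rho_\af);q\bigr).
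\end{align*}
In finite type $\mathsf A$, the same formula gives the Schur coefficients of Catalan functions.

\begin{fthm}[$\doteq$ Theorem~\ref{thm:aff} and Corollary~\ref{cor:pos}]\label{fthm:aff}
Let $\g=\mathfrak{sl}(n)$. For every root ideal $\Psi\subset\Delta^+_\af$ and all dominant weights $\la,\mu$ of the same positive level, we have
\begin{equation}\label{eqn:V}
H^{>0}\bigl(\tbB,L(\la)\otimes\C_{-\mu}\otimes\C[\gn(\Psi)]\bigr)=0.
\end{equation}
In particular, $K^\Psi_{\la,\mu}(q)\in\Z_{\ge0}[q]$.
\end{fthm}

The case $\Psi=\Delta^+_\af$ is Slofstra's theorem in type $\mathsf A$. For parabolic $\Psi$, we obtain the affine form of the Shimozono--Weyman conjecture, and hence positive $q$-analogues of the branching multiplicities of $L(\la)$ to Levi subalgebras. The restriction on $\g$ is necessary:

\begin{fthm}[$\doteq$ Theorem~\ref{thm:sharp}]\label{fthm:sharp}
Let $\g$ be simple of rank at least three. Then \eqref{eqn:V} holds for all $\Psi,\la,\mu$ as above if and only if $\g$ is of type $\mathsf A$.
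\end{fthm}

This settles the affine form of Broer's question for all untwisted types except $\mathsf C_2$ and $\mathsf G_2$, which we leave open.

Theorem~\ref{fthm:main} also places Catalan functions in the two-dimensional field theory of~\cite{AGP}. For a finite root ideal $\Psi$ and a dominant weight $\bar\mu$ of $G$, let $\mathbf H(\Psi;\bar\mu)$ be the graded character of $H^0(T^*_\Psi X,\cO(\bar\mu))$. The Catalan function is the polynomial part of the dual character for $\GL(n)$.

\begin{fcor}[$\doteq$ Corollary~\ref{cor:Ver}]\label{fcor:Ver}
Let $g\ge2$. Consider the stack of traceless logarithmic Higgs bundles whose residue at $p\in S$ lies in the finite root ideal $\Psi_p$. For dominant $\bmu$ of level $k>0$, the cohomology of $\cL(\bmu)$ on this stack is concentrated in degree zero, and has graded dimension
\[
\sum_{f\in\Xi}\theta(f)^{1-g}\prod_{p\in S}\mathbf H(\Psi_p;\bar\mu_p)(f).
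\]
Here $\bar\mu_p$ is the finite part of $\mu_p$, and $\Xi$ and $\theta$ are the Bethe roots and weights of the equivariant Verlinde formula at level $k$.
\end{fcor}

The proof of Theorem~\ref{fthm:main} starts from a feature of periodic matrices. Each diagonal segment cut out by a periodic Dyck path is the diagonal of an Iwahori semi-invariant minor. The product of these minors defines a log canonical divisor. By its invariance, this divisor transfers to the moduli of Higgs bundles, where it is anticanonical. The Ambro--Fujino vanishing theorem then treats the case $\deg M\gg0$, once a degeneration of the diagonal has dealt with singular weights. Finally, we express the dependence on $M$ through a complex on a symmetric power of $C$. This gives all $M$, and localizing the same complex at a point gives Theorem~\ref{fthm:aff}.

Section~1 collects notation and the results that we quote. Section~2 constructs the divisor and proves a finite-dimensional vanishing theorem. Section~3 sets up the stack of Higgs bundles, and Section~4 proves Theorem~\ref{fthm:main}. The remaining statements are derived in Section~5.

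\section{Preliminaries}

We work over $\C$. Weights are integral, and duals of lattices are continuous duals. Pullbacks of line bundles and divisors are usually denoted by the same symbols.

\subsection{Loop groups}

Fix $n\ge2$ and put $\cK:=\C(\!(z)\!)$. Extend the standard basis of $\cK^n$ to vectors $e_i$ ($i\in\Z$) by $ze_i=e_{i-n}$, and let $\mathtt L_j$ be the lattice generated by the $e_i$ with $i\le j$. For $\phi\in\mathfrak{gl}(n,\cK)$, write $\phi e_j=\sum_i\phi_{ij}e_i$, so that $\phi_{i+n,j+n}=\phi_{ij}$.

For a nonempty subset $J=J+n$ of $\Z$, set
\[
\gp_J:=\{\phi\mid\phi\mathtt L_j\subset\mathtt L_j\ (j\in J)\},\qquad
\bP_J:=\gp_J\cap\SL(n,\cK),\qquad\bI:=\bP_\Z.
\]
The \emph{blocks} of $J$ are the intervals $(j,j']$ between consecutive elements of $J$. Let $G_J:=\prod\GL(W)$, where $W$ is the span of the $e_i$ in a block and the product is over blocks modulo $n$. It acts on $\cK^n$ by periodic block-diagonal matrices. If $B_J$ is its upper triangular subgroup, then
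\[
X_J:=G_J/B_J\cong\bP_J/\bI.
\]
For $\g=\mathfrak{sl}(n)$, the group $\tbB$ is $\bI$ extended by the loop rotation and the center. The indices of the simple roots $\alpha_j$ and the fundamental weights $\La_j$ are read modulo $n$.

\subsection{Root ideals and periodic Dyck paths}

For a periodic Dyck path $h$, we put
\[
\ga(h):=\{\phi\mid\phi\mathtt L_j\subset\mathtt L_{h(j)}\ (j\in\Z)\}
=\{\phi\mid\phi_{ij}=0\text{ for }i>h(j)\},
\]
and write $\ga^\circ(h)$ for its traceless part. The lattice $\ga(h)$ is stable under left and right multiplication by $\gp_\Z$. For the path $h(j)=j-d$, we write $\gm^d:=\ga(h)$.

\begin{lem}\label{lem:ideal}
Every nonempty root ideal $\Psi\subset\Delta^+_\af$ of $\mathfrak{sl}(n)$ satisfies $\gn(\Psi)=\ga^\circ(h)$ for some periodic Dyck path $h$.
\end{lem}

\begin{proof}
The position $(i,j)$ with $i<j$ has root $\alpha_i+\cdots+\alpha_{j-1}$. The positions with root in $\Psi$ form a nonempty periodic set, stable under decreasing $i$ and increasing $j$. Let $h(j)$ be the largest $i$ such that $(i,j)$ belongs to this set.
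\end{proof}

\subsection{Log canonical pairs}

\begin{thm}[Ambro, Fujino; see {\cite[Theorem~6.3]{Fuj11}}]\label{thm:AF}
Let $U$ be a smooth variety, and let $\Delta$ be an effective $\Q$-divisor such that $(U,\Delta)$ is log canonical. Let $f\colon U\to Y$ be a projective morphism, with $Y$ projective over an affine variety. If $D$ is a divisor with $D-(K_U+\Delta)\sim_\Q f^*A$ for an ample $\Q$-divisor $A$, then $H^{>0}(Y,f_*\cO_U(D))=0$.
\end{thm}

\begin{proof}
The cited theorem treats the case in which $\Delta$ has simple normal crossing support. In general, take a log resolution $\eta\colon U'\to U$, and write $\eta^*(K_U+\Delta)=K_{U'}+\Delta_+-\Delta_-$, with $\Delta_\pm$ effective and without common components. Apply that case to the boundary $\Delta_++\lceil\Delta_-\rceil-\Delta_-$ and the divisor $D':=\eta^*D+\lceil\Delta_-\rceil$. Since $\Delta_-$ is exceptional, $\eta_*\cO(D')=\cO(D)$.
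\end{proof}

\subsection{Bott--Samelson varieties}

On $X_J$, let $\omega_i$ be the classes of the line bundles $\det F_i^\vee$, where $F_i$ runs over the proper nonzero tautological subbundles of all factors. Put $\rho:=\sum_i\omega_i$.

Let $Z_0$ be a smooth projective variety with a morphism $F^0\colon Z_0\to X_J$, and let $(i_1,\dots,i_s)$ be a word. Let $Z\to Z_0$ be the tower of $\P^1$-bundles parametrizing flags $F^1,\dots,F^s$ such that $F^t$ and $F^{t-1}$ agree away from the index $i_t$. The divisors $D_t:=\{F^t=F^{t-1}\}$ have simple normal crossings. We write $\omega^t_i$ and $\rho^t$ for the pullbacks along $F^t$.

\begin{lem}\label{lem:BS}
The following statements hold:
\begin{enumerate}
\item $K_Z+\sum_tD_t+\rho^s\sim K_{Z_0}+\rho^0$.
\item For suitable rational numbers $0<\epsilon_t<1$, the class $\rho^s+\sum_t\epsilon_tD_t$ is the pullback of an ample class along $(F^0,\dots,F^s)\colon Z\to X_J^{s+1}$.
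\item If $Z_0$ is a point, then $\sum_t\epsilon_tD_t$ is ample for suitable rational numbers $0<\epsilon_t<1$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $i=i_t$. The divisor $D_t$ is the zero locus of $F^t_i/F^t_{i-1}\to F^t_{i+1}/F^{t-1}_i$. Hence
\[
D_t\sim\omega_i^t+\omega_i^{t-1}-\omega^t_{i-1}-\omega^t_{i+1},
\]
where the classes of the zero and full subspaces are trivial. The relative anticanonical class of the $t$-th stage is $2\omega^t_i-\omega^t_{i-1}-\omega^t_{i+1}\sim D_t+\rho^t-\rho^{t-1}$. This proves (1).

Let $A$ be a strictly positive combination of the $\omega^u_j$ with $u\ge t$. Since $\omega^{t-1}_j=\omega^t_j$ for $j\ne i$, the class $A+\epsilon D_t$ is, for small $\epsilon>0$, a strictly positive combination of those with $u\ge t-1$. Descending induction gives (2). For (3), note that $D_t$ is relatively ample for the $t$-th stage, and take $1>\epsilon_1\gg\cdots\gg\epsilon_s>0$.
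\end{proof}

If $Z_0$ is a point and the word is reduced, then $\psi:=F^s$ resolves a translate $X'$ of a Schubert variety. By Ramanathan's theorem (see~\cite[Notation and \S1]{Bri02}),
\begin{equation}\label{eqn:Ram}
R\psi_*\cO_Z=\cO_{X'},\qquad R\psi_*\cO_Z(K_Z+\rho^s)=\cO_{X'}(-\partial X').
\end{equation}

\begin{thm}[Brion {\cite[Theorem~2 and Corollary~1]{Bri02}}]\label{thm:Brion}
There is a flat family of subschemes of $X_J\times X_J$ over an affine space, whose general fibers are translates of the diagonal under $G_J\times G_J$. The structure sheaf of its special fiber is filtered by the sheaves $\cO_{X_w}\boxtimes\cO_{X^w}(-\partial X^w)$, where $X_w$ and $X^w$ are the Schubert and opposite Schubert varieties.
\end{thm}

\subsection{Parabolic bundles}\label{subsec:par}

Let $F_{p,\bullet}$ be the flag at $p\in S$. For $0\le j\le n$, let $E_{p,j}$ be the preimage of $F_{p,j}$ in the completed stalk of $E$, and put $E_{p,j-n}:=zE_{p,j}$ for a local coordinate $z$. This chain defines an $\bI$-torsor on $\cB$ for each $p$. For weights $\mu_p=\sum_{j=1}^nm_{p,j}\La_j$ of level $k=\sum_jm_{p,j}$, we set
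\[
\cL(\bmu):=\cD^{k}\otimes\bigotimes_{p,j}(\det F_{p,j})^{-m_{p,j}},
\qquad\cD:=\det R\Gamma(C,E)^{-1}.
\]

Assume that $\bmu$ is dominant and $k>0$. Put $J_p:=\{j\in\Z\mid m_{p,j}>0\}$, with $j$ read modulo $n$. Retaining only the lattices $E_{p,j}$ with $j\in J_p$ defines a bundle $\cB\to\cB_\bmu$ with fiber $\prod_pX_{J_p}$, along which $\cL(\bmu)$ descends. Let $\cP$ be the sheaf of endomorphisms preserving the retained lattices. For a line bundle $\Omega$ on $C$, a pair consisting of $E\in\cB_\bmu$ and $\phi\in H^0(C,\cP\otimes\Omega)$ is \emph{semistable} if
\[
\sigma_\bmu(E'):=k\deg E'+\sum_{p,j}m_{p,j}\Bigl(\dim(E'_p\cap F_{p,j})-\frac jn\operatorname{rk}E'\Bigr)\le0
\]
for every $\phi$-invariant subbundle $E'$. This is the usual parabolic slope condition, and depends only on the retained lattices. Let $\cM_\bmu(\Omega)$ be the stack of semistable pairs.

\begin{thm}[Yokogawa \cite{Yok93}; see also \cite{Sim94,BR93}]\label{thm:Yok}
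The stack $\cM_\bmu(\Omega)$ has a good moduli space $Y_\bmu(\Omega)$, constructed as a GIT quotient. It is projective over the Hitchin base $\bigoplus_{i=1}^nH^0(C,\Omega^i)$, and a positive power of $\cL(\bmu)$ descends to an ample line bundle on it. If all semistable pairs are stable, then $\cM_\bmu(\Omega)\to Y_\bmu(\Omega)$ is a gerbe for the center of $G$.
\end{thm}

The polarization can be identified as follows. Parabolic Higgs bundles are equivariant Higgs bundles on a ramified cover of $C$, and forgetting the equivariance is a finite map of moduli spaces. The determinant bundle on the cover is the GIT polarization of~\cite{Sim94}, and it pulls back to a power of $\cL(\bmu)$ by~\cite{BR93}.

\begin{thm}[Kashiwara \cite{Kas90}, Teleman \cite{Tel98}]\label{thm:BW}
Let $C=\P^1$ and $S=\{0,\infty\}$, and let $\la,\mu$ be dominant of level $k>0$. There is a dominant weight $\mu_\infty$ of level $k$ such that
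\[
H^i\bigl(\cB,\cL(\mu,\mu_\infty)\otimes\mathcal W\bigr)\cong H^i\bigl(\bI,L(\la)\otimes\C_{-\mu}\otimes W\bigr),
\]
naturally in the finite-dimensional $\bI$-module $W$. Here $\mathcal W$ is the bundle associated with $W$ at the point $0$.
\end{thm}

Indeed, the $\bI$-torsor at $0$ is the thick flag manifold. The cited Borel--Weil theorem says that each $L(\la)$ is the space of sections of a dominant line bundle on it, and that this line bundle has no higher cohomology.

\section{The boundary polynomial and a local vanishing theorem}\label{sec:loc}

We fix a periodic Dyck path $h$ and a subset $J$ as above.

\subsection*{The boundary polynomial}

For $d\in\Z$, put $R_d:=\{i\in\Z\mid i\le h(i+d)\}$. This set indexes the entries $\phi_{i,i+d}$ that are allowed in $\ga(h)$. It is periodic, increases with $d$, and is empty for $d\ll0$. Let $d_0$ be the least integer with $R_{d_0}=\Z$. Then $\gm^{d_0}\subset\ga(h)$.

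\begin{defn}
The \emph{boundary polynomial} of $h$ is the function on $\ga(h)$ given by
\[
F_h(\phi):=\prod_{d<d_0}\ \prod_{[a,b]}\det(\phi_{i,j+d})_{a\le i,j\le b},
\]
where $[a,b]$ runs over the maximal intervals in $R_d$ modulo translation by $n$.
\end{defn}

\begin{ex}
For $\ga(h)=\mathfrak{gl}(n,\C[\![z]\!])$, the polynomial $F_h$ is the product of the lower left minors of $\phi(0)$ of sizes $1,\dots,n-1$. For $\ga(h)=\gm^d$, we have $F_h=1$.
\end{ex}

We call $N\ge1$ \emph{large} for $(h,J)$ if $z^N\gp_J\subset\gm^{d_0}\subset\ga(h)\subset z^{-N}\gp_\Z$ and $F_h$ factors through $\ga(h)/z^N\gp_J$. For such $N$, we put
\[
V:=\ga(h)/z^N\gp_J\ \subset\ \A:=z^{-N}\gp_J/z^N\gp_J.
\]
The group $G_J\times G_J$ acts on $\A$ by $(g,g')\phi=g\phi g'^{-1}$, and $B_J\times B_J$ preserves $V$.

\begin{prop}\label{prop:F}
The polynomial $F_h$ is semi-invariant under left and right multiplication by $\gp_\Z^\times$, and the line $\C F_h$ has the same character as $\det(\ga(h)/\gm^{d_0})^\vee$. The pair $(V,\dv F_h)$ is log canonical.
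\end{prop}

\begin{proof}
Let $[a,b]$ be a maximal interval in $R_d$. Since $a-1$ and $b+1$ do not belong to $R_d$, we have $h(a+d-1)\le a-1$ and $h(b+d)\le h(b+d+1)\le b$. Thus every $\phi\in\ga(h)$ induces a map
\[
\mathtt L_{b+d}/\mathtt L_{a+d-1}\longrightarrow\mathtt L_b/\mathtt L_{a-1}.
\]
Its determinant is the corresponding factor of $F_h$, which is therefore semi-invariant.

Give $\phi_{ij}$ the weight $(j-i)^2$. In this factor, the term indexed by a permutation $\tau$ of $[a,b]$ has weight
\[
\sum_i(\tau(i)+d-i)^2=(b-a+1)d^2+\sum_i(\tau(i)-i)^2.
\]
The minimum is attained only at $\tau=\mathrm{id}$. Hence the part of $F_h$ of lowest weight is
\[
\prod_{d<d_0}\ \prod_{i\in R_d/n\Z}\phi_{i,i+d},
\]
the product of all coordinates of $\ga(h)/\gm^{d_0}$, each taken once. This determines the character. It also shows that a torus degenerates $\dv F_h$ to a reduced union of coordinate hyperplanes. By the semicontinuity of log canonical thresholds~\cite[\S9.5]{Laz04}, the pair is log canonical at the origin. As $F_h$ is homogeneous, it is log canonical everywhere.
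\end{proof}

\begin{rem}
Products of minors with squarefree initial terms are familiar from Frobenius splitting~\cite{MvdK92,Knu09}. For a finite root ideal, the diagonal segments that meet the border of the matrix do not give semi-invariant minors in general. A periodic matrix has no border.
\end{rem}

\subsection*{Vanishing along a parahoric subgroup}

\begin{lem}\label{lem:one}
Let $Z'\to X_J$ be a Bott--Samelson resolution of a translate of a Schubert variety. Let $Q_1,\dots,Q_m$ be tautological quotient bundles $W/F_c$ of the factors of $X_J$, with repetitions allowed. Then, for all $r_a\ge0$,
\[
H^{>0}\Bigl(Z',\cO(K_{Z'}+\rho)\otimes\bigotimes_a\Sym^{r_a}Q_a\Bigr)=0.
\]
\end{lem}

\begin{proof}
Order the bundles $Q_a=W_a/F_{c_a}$ so that $c_a$ is nonincreasing. For each $a$, choose a reduced word for the longest element of the Weyl group of $\GL(W_a/F_{c_a})$. Let $Z\to Z_0:=Z'$ be the tower defined by the concatenation of these words.

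The first $a$ words do not move the subspace $F_{c_a}\subset W_a$. The stage given by the $a$-th word is thus a resolution of the flag bundle of $Q_a$. Let $\mathcal N_a$ be the quotient of $W_a$ by the hyperplane in the last flag of this stage. The line bundle $\mathcal N:=\bigotimes_a\mathcal N_a^{r_a}$ is nef, and its derived direct image on $Z'$ is $\bigotimes_a\Sym^{r_a}Q_a$. By Lemma~\ref{lem:BS}(1)(2),
\[
K_{Z'}+\rho^0+\mathcal N\sim K_Z+\sum_t(1-\epsilon_t)D_t+\Bigl(\mathcal N+\rho^s+\sum_t\epsilon_tD_t\Bigr).
\]
The last term is nef and big, because $Z\to X_J^{s+1}$ is birational onto its image. The Kawamata--Viehweg theorem gives the assertion.
\end{proof}

\begin{thm}\label{thm:loc}
For the conjugation action of $\bI$ on $V$, we have $H^{>0}(\bP_J\times^\bI V,\cO)=0$.
\end{thm}

\begin{proof}
Let $\mathcal S_r$ be the equivariant bundle on $X_J\times X_J$ associated with the $(B_J\times B_J)$-module $\Sym^rV^\vee$. We must show that its restriction to the diagonal has no higher cohomology. By Theorem~\ref{thm:Brion}, semicontinuity, and~\eqref{eqn:Ram}, it suffices to prove the following. Let $Z$ and $Z'$ be Bott--Samelson resolutions of translates of Schubert varieties, and let $\cV\subset Z\times Z'\times\A$ be the total space of the bundle associated with $V$. Write $\rho$ and $\rho'$ for the classes pulled back from the two copies of $X_J$. Then
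\begin{equation}\label{eqn:two}
H^{>0}(\cV,\cO(D))=0,\qquad D:=K_{Z'}+\rho'.
\end{equation}

The semi-invariant $F_h$ defines a divisor $\Delta$ on $\cV$. By Proposition~\ref{prop:F}, the class $K_\cV+\Delta-K_{Z\times Z'}$ is associated with the character
\[
\det V^\vee\otimes\det(\ga(h)/\gm^{d_0})=\det(\gm^{d_0}/z^N\gp_J)^\vee.
\]
As $j$ runs through a block, the number of coordinates of $\gm^{d_0}/z^N\gp_J$ in column $j$ is $j$ plus a constant. As $i$ runs through a block, their number in row $i$ is $-i$ plus a constant. The coordinate $\phi_{ij}$ corresponds to the line bundle $(F_i/F_{i-1})^{-1}\boxtimes(F_j/F_{j-1})$. On each factor of $X_J$, we have $\bigotimes_j(F_j/F_{j-1})^j\cong\cO(\rho)$. Therefore
\[
K_\cV+\Delta\sim(K_Z+\rho)+(K_{Z'}+\rho')\sim D-\sum_tD_t,
\]
where the $D_t$ are the boundary divisors of $Z$.

Take the ample divisor $A=\sum_t\epsilon_tD_t$ of Lemma~\ref{lem:BS}(3), and put $\Delta':=\Delta+\sum_t(1-\epsilon_t)D_t$. The pair $(\cV,\Delta')$ is locally a product of log canonical pairs, and $D-(K_\cV+\Delta')\sim_\Q A$. For the projection $f\colon\cV\to Z\times\A$, Theorem~\ref{thm:AF} gives
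\[
H^{>0}(Z\times\A,f_*\cO(D))=0.
\]

It remains to show that $R^{>0}f_*\cO(D)=0$. Locally on $Z$, the space $\cV$ is the product of the base with the bundle on $Z'$ defined by the second copy of $B_J$. For this action, $V^\vee$ is a direct sum of modules $W/F_c$. Indeed, the coordinates in a fixed row and a fixed block of columns span a copy of $W$, and those that vanish on $V$ form an initial segment of the block. Lemma~\ref{lem:one} thus gives the required vanishing, and~\eqref{eqn:two} follows.
\end{proof}

\section{Construction of the stack $\sX_\bh(M)$}\label{sec:X}

We fix $C$, $S$, $\bh$, and a dominant $\bmu$ of level $k>0$. We also fix an integer $N$ that is large for every $(h_p,J_p)$. Let $V_p\subset\A_p$ be the spaces attached to $p$ in Section~\ref{sec:loc}. Let $\overline\bI_p\subset\overline\bP_p$ be the quotients of $\bI\subset\bP_{J_p}$ by $\bP_{J_p}\cap(1+z^{2N}\gp_{J_p})$. These algebraic groups act on $V_p$ and $\A_p$ by conjugation.

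Let $\sX=\sX_\bh(M)$ be the classical stack of pairs $(E,\phi)$ with $E\in\cB$ and $\phi\in H^0(C,\cE_\bh\otimes M)$. Put $\Omega:=M(NS)$, so that $\cE_\bh\otimes M\subset\cP\otimes\Omega$. Let $\sX^\sst\subset\sX$ be the open substack of $\bmu$-semistable pairs. After choosing a coordinate and a trivialization of $M$ at each $p$, the expansion of $\phi$ gives a Cartesian square
\begin{equation}\label{eqn:square}
\vcenter{\xymatrix{
\sX^\sst\ar[r]\ar[d]_\pi&\prod_p[V_p/\overline\bI_p]\ar[d]\\
\cM_\bmu(\Omega)\ar[r]^-{\mathsf{ev}}&\prod_p[\A_p/\overline\bP_p].
}}
\end{equation}
In this section, we assume that
\begin{equation}\label{eqn:deg}
\deg M>2g-2+(N+1)|S|.
\end{equation}

\begin{lem}\label{lem:smooth}
The morphism $\mathsf{ev}$ is smooth.
\end{lem}

\begin{proof}
After base change to $\prod_p\A_p$, the source parametrizes pairs $(E,\phi)$ with a level structure of order $2N$ along $S$. Deformations of the bundle with its level structure are unobstructed, and form a torsor under $H^1(\cP^\circ(-2NS))$, where $\cP^\circ$ is the traceless part of $\cP$. Given such a deformation and a deformation of the point of $\prod_p\A_p$, the obstruction to lifting $\phi$ lies in $H^1(\cP\otimes M(-NS))$. Changing the former deformation by $\xi$ changes the obstruction by $[\xi,\phi]$. It therefore suffices to show that
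\[
[\,\cdot\,,\phi]\colon H^1(\cP^\circ(-2NS))\longrightarrow H^1(\cP\otimes M(-NS))
\]
is surjective.

The trace pairing gives $\cP^\vee\subset\cP(S)$. By Serre duality, a linear form on the cokernel is a section $\psi$ of $\cP\otimes K_C\otimes M^{-1}((N+1)S)$ such that $[\phi,\psi]$ is orthogonal to the traceless endomorphisms. This commutator is scalar and traceless, hence zero. By~\eqref{eqn:deg}, $\psi$ is a morphism from a semistable parabolic Higgs bundle to its twist by a line bundle of negative degree. Thus $\psi=0$.
\end{proof}

\begin{thm}\label{thm:str}
The stack $\sX^\sst$ is smooth, and has the following properties:
\begin{enumerate}
\item $R^{>0}\pi_*\cO_{\sX^\sst}=0$.
\item There is an effective divisor $\Delta$ such that $(\sX^\sst,\Delta)$ is log canonical and $K_{\sX^\sst}+\Delta\sim0$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma~\ref{lem:smooth}, the top map of~\eqref{eqn:square} is smooth, and so is $\sX^\sst$. The right vertical map is the quotient of the product of the maps $\bP_{J_p}\times^\bI V_p\to\A_p$. Hence (1) follows from Theorem~\ref{thm:loc} and flat base change.

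Let $\Delta$ be the pullback of $\sum_p\dv F_{h_p}$. The pair is log canonical by Proposition~\ref{prop:F} and smoothness. Let $\cE_d$ denote the sheaf $\cE_\bh$ for the lattice $\gm^d$ at every point of $S$. The tangent complex of $\sX^\sst$ is $R\Gamma(\cE_0^\circ\to\cE_\bh\otimes M)[1]$, since the obstruction group vanishes by the proof of Lemma~\ref{lem:smooth}. Thus
\[
K_{\sX^\sst}\cong\det R\Gamma(\cE_0)\otimes\det R\Gamma(\cE_\bh\otimes M)^{-1}.
\]
We may omit $M$ from this formula. Indeed, $M$ is represented by a divisor disjoint from $S$, and $\det\End(E_x)$ is trivial for $x\notin S$. For $d\gg0$, both $\cE_0$ and $\cE_\bh$ contain $\cE_d$. The quotients are supported on $S$, and are associated with the $\bI$-modules $\gm^0/\gm^d$ and $\ga(h_p)/\gm^d$. Every $\gm^e/\gm^{e+1}$ has trivial determinant, because it has one entry in each row and each column modulo $n$. It follows that $K_{\sX^\sst}$ is associated with the characters $\det(\ga(h_p)/\gm^{d_0})^\vee$, where $d_0$ depends on $p$. By Proposition~\ref{prop:F}, this line bundle is $\cO(-\Delta)$.
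\end{proof}

\section{Cohomology of the stack $\sX_\bh(M)$}

We keep the data of Section~\ref{sec:X}, and abbreviate $\cL:=\cL(\bmu)$.

Choose a collection $\bmu'$ of regular dominant weights of a common level such that, for every proper nonzero subbundle $E'$ of every $E\in\cB$,
\[
\sigma_{\bmu'}(E')\ne0,\qquad\sigma_\bmu(E')>0\ \Longrightarrow\ \sigma_{\bmu'}(E')>0.
\]
One can add a generic regular dominant collection to a large multiple of $\bmu$. Indeed, only finitely many numerical types of $E'$ matter, and each gives a nonzero linear form in the weights because $S\ne\varnothing$. This choice does not depend on $M$. The $\bmu'$-stable pairs form an open substack $\sX'\subset\sX^\sst$.

\begin{lem}\label{lem:zero}
Under the assumption~\eqref{eqn:deg}, the restriction map $H^i(\sX^\sst,\cL)\to H^i(\sX',\cL)$ is zero for all $i>0$.
\end{lem}

\begin{proof}
If the center of $G$ acts nontrivially on $\cL$, both groups vanish. Assume that it acts trivially. Put $Y:=Y_\bmu(\Omega)$, and let $f\colon\sX^\sst\to Y$ and $f'\colon\sX'\to Y$ be the natural maps.

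The stack $\sX'$ is smooth and is closed in $\cM_{\bmu'}(\Omega)$. By Theorem~\ref{thm:Yok}, it is a gerbe over a smooth scheme that is projective over the Hitchin base, and hence over $Y$. The line bundle $\cL$ and the divisor $\Delta$ descend to this scheme. By Theorems~\ref{thm:str}(2) and~\ref{thm:Yok}, the class $\cL-(K+\Delta)$ is the pullback of an ample $\Q$-divisor on $Y$. Theorem~\ref{thm:AF} gives $H^i(Y,f'_*\cL)=0$.

On the other hand, $\cL$ descends along $\pi$, and the direct image along $\cM_\bmu(\Omega)\to Y$ is exact. Theorem~\ref{thm:str}(1) therefore gives $H^i(\sX^\sst,\cL)=H^i(Y,f_*\cL)$. Hence the restriction map factors through $H^i(Y,f'_*\cL)$.
\end{proof}

\begin{prop}\label{prop:large}
Fix $i>0$ and $r\ge0$. If $\deg M$ is sufficiently large, then
\[
H^i\bigl(\cB,\cL\otimes\Sym^r\bE_\bh(M)^\vee\bigr)=0.
\]
\end{prop}

\begin{proof}
Denote this group by $H$. Using the Harder--Narasimhan stratification, choose an open substack $\cU\subset\cB$ of finite type whose complement has codimension greater than $i+r$. The stack $\cB$ is smooth, and $\Sym^r\bE_\bh(M)^\vee$ is locally a complex of vector bundles in degrees $[-r,0]$. Hence the restriction from $\cB$ to $\cU$ is injective on $H$, for every $M$.

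For $E\in\cU$, the subbundles $E'$ with $\sigma_{\bmu'}(E')>0$ have degree bounded below. They form a family of dimension at most $c$, for a constant $c$ independent of $E$ and $M$. Choose distinct points $x_1,\dots,x_{c+i+1}$ of $C\setminus S$. For $\deg M\gg0$, we have
\[
H^1\bigl(C,\cE_\bh\otimes M(-\textstyle\sum_ax_a)\bigr)=0\qquad(E\in\cU).
\]
Then $\sX_\cU:=\sX\times_\cB\cU$ is the total space of the vector bundle $\bE_\bh(M)|_\cU$, so $H$ injects into $H^i(\sX_\cU,\cL)$. Moreover, the values $\phi(x_a)$ are arbitrary, so the preservation of a given $E'$ imposes at least $c+i+1$ independent linear conditions on $\phi$. The complement of $\sX'$ in the smooth stack $\sX_\cU$ thus has codimension greater than $i$. Consequently,
\[
H\longrightarrow H^i(\sX_\cU\cap\sX',\cL)
\]
is injective.

The complex $\Sym^r\bE_\bh(M)^\vee$ maps to its zeroth cohomology sheaf, which consists of the functions of degree $r$ on $\sX$. Hence the last map factors as
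\[
H\to H^i(\sX,\cL)\to H^i(\sX^\sst,\cL)\to H^i(\sX',\cL)\to H^i(\sX_\cU\cap\sX',\cL).
\]
It is zero by Lemma~\ref{lem:zero}, and so $H=0$.
\end{proof}

We now remove the condition on $M$. Let $C^{(r)}$ be the $r$-th symmetric power of $C$. For a vector bundle $\cE$ on $\cB\times C$, let $\cE^{(r)}$ be the $\mathfrak S_r$-invariant part of the direct image of $\cE^{\boxtimes r}$ along the finite flat map $\cB\times C^r\to\cB\times C^{(r)}$. It is a vector bundle. The line bundle $M^{\boxtimes r}$ descends to a line bundle $M_{(r)}$ on $C^{(r)}$, which is ample if $M$ is. For a perfect complex $\mathcal F$ on $C^{(r)}$, put
\[
\Phi_\cE(\mathcal F):=R\Gamma\bigl(\cB\times C^{(r)},\cL\otimes(\cE^{(r)})^\vee\otimes K_{C^{(r)}}\otimes\mathcal F\bigr)[r].
\]

\begin{lem}\label{lem:sym}
If $\bE$ is the derived direct image of $\cE\otimes M$ to $\cB$, then
\[
R\Gamma(\cB,\cL\otimes\Sym^r\bE^\vee)\cong\Phi_\cE(M_{(r)}^{-1}).
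\]
\end{lem}

\begin{proof}
Taking $\mathfrak S_r$-invariants in the K\"unneth formula identifies $\Sym^r\bE$ with the derived direct image of $\cE^{(r)}\otimes M_{(r)}$. Apply Serre duality along $C^{(r)}$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\bE$ be $\bE_\bh(M)$ or $\bE^\circ_\bh(M)$, where $M$ is any line bundle on $C$. Then $H^{>0}(\cB,\cL(\bmu)\otimes\Sym^r\bE^\vee)=0$ for all $r\ge0$.
\end{thm}

\begin{proof}
We first take $\bE=\bE_\bh(M)$ and $\Phi=\Phi_{\cE_\bh}$. Fix $i>0$. On $C^{(r)}$, choose an exact sequence
\[
0\to\mathcal R\to\mathcal F_r\to\cdots\to\mathcal F_0\to M_{(r)}^{-1}\to0,
\]
where each $\mathcal F_t$ is a direct sum of copies of $A_{(r)}^{-1}$ for a line bundle $A$ of very large degree, depending on $t$. By Proposition~\ref{prop:large} and Lemma~\ref{lem:sym}, we can arrange that $H^{i+t}\Phi(\mathcal F_t)=0$ for $0\le t\le r$. Hence $H^i\Phi(\mathcal F_\bullet)=0$. Since $\dim C^{(r)}=r$, the group
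\[
\operatorname{Ext}^{r+1}(M_{(r)}^{-1},\mathcal R)=H^{r+1}(C^{(r)},M_{(r)}\otimes\mathcal R)
\]
vanishes. Thus $M_{(r)}^{-1}$ is a direct summand of $\mathcal F_\bullet$ in the derived category, and $H^i\Phi(M_{(r)}^{-1})=0$.

For the traceless case, note that the trace identifies $\cE_\bh/\cE^\circ_\bh$ with a line bundle pulled back from $C$. This gives an exact triangle
\[
\bE_\bh(M)^\vee\longrightarrow\bE^\circ_\bh(M)^\vee\longrightarrow\Gamma\otimes\cO_\cB,
\]
where $\Gamma$ is a complex of vector spaces in degrees $-2$ and $-1$. Hence $\Sym^r\bE^\circ_\bh(M)^\vee$ is filtered by the complexes $\Sym^a\bE_\bh(M)^\vee\otimes\Sym^{r-a}\Gamma$. As $\Sym^{r-a}\Gamma$ lies in nonpositive degrees, the assertion follows from the first case.
\end{proof}

\section{Consequences}

\subsection{Vanishing theorems}

\begin{lem}[cf.~{\cite{TW09}}]\label{lem:coh}
Let $C=\P^1$, and let $\cV$ be a vector bundle on $\cB\times\P^r$. Each higher direct image of $\cV$ on $\P^r$ is coherent.
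\end{lem}

\begin{proof}
Forgetting the flags, we obtain a perfect complex $\cV'$ on $\Bun_G\times\P^r$. The stack $\Bun_G$ is stratified by the points $E_a=\bigoplus_i\cO(a_i)$, with normal spaces $N_a=H^1(\End E_a)$. There are finitely many strata of each codimension, so only finitely many contribute to a given cohomological degree. The direct image with supports in a stratum is filtered by the complexes
\[
R\Gamma\bigl(\Aut(E_a),\cV'|_{E_a}\otimes\det N_a\otimes\Sym^sN_a\bigr)[-\dim N_a]\qquad(s\ge0),
\]
which have coherent cohomology on $\P^r$. They vanish for $s\gg0$, because the cocharacter $a$ is central in a Levi subgroup of $\Aut(E_a)$ and has strictly negative weights on $N_a$.
\end{proof}

The next proof uses duality in the manner of Hacon's approach to generic vanishing~\cite{Hac04}.

\begin{thm}\label{thm:aff}
Let $h$ be a periodic Dyck path, and let $\la,\mu$ be dominant of level $k>0$. Then
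\[
H^{>0}\bigl(\bI,L(\la)\otimes\C_{-\mu}\otimes\C[\ga^\circ(h)]\bigr)=0.
\]
\end{thm}

\begin{proof}
We use the setting of Theorem~\ref{thm:BW}, with $\cL=\cL(\mu,\mu_\infty)$, $h_0=h$, and any $h_\infty$. Fix $r\ge0$, put $\cE:=\cE^\circ_\bh$, and let $\cG$ be the derived direct image of $\cL\otimes(\cE^{(r)})^\vee$ on $C^{(r)}=\P^r$. Every line bundle on $\P^r$ has the form $M_{(r)}$. Hence Theorem~\ref{thm:main} and Lemma~\ref{lem:sym} give
\begin{equation}\label{eqn:G}
H^j(\P^r,\cG(m))=0\qquad(j>r,\ m\in\Z).
\end{equation}
The complex $\cG$ lies in nonnegative degrees, and has coherent cohomology by Lemma~\ref{lem:coh}. Taking $m\gg0$ in~\eqref{eqn:G} shows that $\mathcal H^j(\cG)=0$ for $j>r$, so $\cG$ is perfect. By Serre duality, \eqref{eqn:G} says that $H^{<0}(\P^r,\cG^\vee(m))=0$ for all $m$. Taking $m\gg0$ again, we find that $\mathcal H^{<0}(\cG^\vee)=0$.

Let $y\in C^{(r)}$ be the divisor $r\cdot[0]$, and let $\mathcal I_y$ be its ideal sheaf. Put $\mathcal Q_m:=\Hom_\C(\cO/\mathcal I_y^m,\C)$. The limit $\mathcal Q:=\varinjlim\mathcal Q_m$ is the injective hull of the residue field at $y$. Therefore
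\begin{equation}\label{eqn:Q}
\varinjlim_mH^i(\P^r,\cG\otimes^L\mathcal Q_m)=\Hom\bigl(\mathcal H^{-i}(\cG^\vee),\mathcal Q\bigr)=0\qquad(i>0).
\end{equation}

The completion of $\cE^{(r)}$ along $\cB\times\{y\}$ is associated with the $\bI$-module of $\mathfrak S_r$-invariants in the completed $r$-th tensor power of $\ga^\circ(h)$. Let $W_m$ be the dual of the reduction of this module modulo $\mathcal I_y^m$. Then $W_m$ is finite-dimensional, and $\varinjlim W_m=\Sym^r\ga^\circ(h)^\vee$. The projection formula and Theorem~\ref{thm:BW} give
\[
H^i(\P^r,\cG\otimes^L\mathcal Q_m)\cong H^i(\cB,\cL\otimes\mathcal W_m)\cong H^i(\bI,L(\la)\otimes\C_{-\mu}\otimes W_m).
\]
Since the cohomology of $\bI$ commutes with direct limits, \eqref{eqn:Q} proves the theorem.
\end{proof}

\begin{cor}\label{cor:pos}
For $\g=\mathfrak{sl}(n)$, the vanishing~\eqref{eqn:V} holds for every root ideal $\Psi\subset\Delta^+_\af$, and
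\[
K^\Psi_{\la,\mu}(q)=\sum_{r\ge0}q^r\dim\bigl(L(\la)\otimes\C_{-\mu}\otimes\Sym^r\gn(\Psi)^\vee\bigr)^{\tbB}.
\]
\end{cor}

\begin{proof}
The cohomology of $\tbB$ is the part of the cohomology of $\bI$ fixed by the loop rotation. Thus~\eqref{eqn:V} follows from Lemma~\ref{lem:ideal} and Theorem~\ref{thm:aff}; for $\Psi=\varnothing$, use the summand of polynomial degree zero. This cohomology is computed by the weight zero part of
\begin{equation}\label{eqn:CE}
\textstyle\bigwedge^\bullet\gn(\Delta^+_\af)^\vee\otimes L(\la)\otimes\C_{-\mu}\otimes\C[\gn(\Psi)],
\end{equation}
which is finite-dimensional. By the Weyl--Kac formula, its graded Euler characteristic is $K^\Psi_{\la,\mu}(q)$.
\end{proof}

\begin{cor}[Kato \cite{Kat}]\label{cor:Kato}
For a root ideal $\Psi$ of $G$ and a dominant weight $\bar\mu$, we have $H^{>0}(T^*_\Psi X,\cO(\bar\mu))=0$.
\end{cor}

\begin{proof}
Enlarge $\Psi$ by all affine roots of positive loop degree. Given a dominant weight $\bar\la$ of $G$, take $\la=k\La_0+\bar\la$ and $\mu=k\La_0+\bar\mu$ with $k\gg0$. Only loop degree zero contributes to the weight zero part of~\eqref{eqn:CE}. This part computes the multiplicity of $V(\bar\la)^\vee$ in $H^\bullet(T^*_\Psi X,\cO(\bar\mu))$, where $V(\bar\la)$ is the irreducible $G$-module of highest weight $\bar\la$.
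\end{proof}

\begin{ex}
Let $n=3$, $\la=\La_0$, and $\mu=\La_0-\delta$. Then
\[
K^\Psi_{\la,\mu}(q)=P_\Psi(\delta;q)-P_\Psi(\delta-\alpha_1;q)-P_\Psi(\delta-\alpha_2;q).
\]
This is $q^2+q^3$ for $\Psi=\Delta^+_\af$, and $2q^2$ for $\Psi=\Delta^+_\af\setminus\{\alpha_0\}$. Thus the monotonicity in $\Psi$ proved in~\cite{Kat} does not extend to affine root ideals.
\end{ex}

Line bundles $M$ of small degree give an analogue of Broer's vanishing theorem for Dolbeault cohomology~\cite{Bro97}.

\begin{cor}
Let $\mathbb L_\cB$ be the cotangent complex of $\cB$, and let $\bmu$ be dominant of positive level. Then $H^j(\cB,\bigwedge^r\mathbb L_\cB\otimes\cL(\bmu))=0$ for $j>r$.
\end{cor}

\begin{proof}
For $h_p(j)=j$ and $M=\cO_C$, we have $\bE^\circ_\bh(M)^\vee=\mathbb L_\cB[1]$. Apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{A Verlinde formula for Catalan functions}

Let $\mathbb T$ be the tangent complex of $\Bun_G$, and fix $k>0$. We use the Teleman--Woodward index formula~\cite{TW09} in the form given in~\cite{AGP,HL}. It provides a finite set $\Xi$ of $\C[\![q]\!]$-points of the maximal torus of $G$, namely the regular solutions of the Bethe equations modulo the Weyl group, and explicit units $\theta(f)\in\C[\![q]\!]$ for $f\in\Xi$. These depend only on $n$ and $k$. For all $G$-modules $U_p$ with associated bundles $\mathcal U_p$ at $p\in S$, they satisfy
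\begin{equation}\label{eqn:TW}
\sum_rq^r\chi\Bigl(\Bun_G,\cD^k\otimes\Sym^r\mathbb T\otimes\bigotimes_p\mathcal U_p\Bigr)
=\sum_{f\in\Xi}\theta(f)^{1-g}\prod_p\ch U_p(f).
\end{equation}

\begin{cor}\label{cor:Ver}
Let $g\ge2$, and let $\Psi_p$ $(p\in S)$ be root ideals of $G$. Let $\sX^\circ$ be the stack of pairs consisting of $E\in\cB$ and a traceless $\phi\in H^0(\End E\otimes K_C(S))$ whose residue at each $p$ lies in $\gn(\Psi_p)$ with respect to the flag. If $\bmu$ is dominant of level $k>0$, then $H^{>0}(\sX^\circ,\cL(\bmu))=0$, and the graded dimension of $H^0(\sX^\circ,\cL(\bmu))$ is
\[
\sum_{f\in\Xi}\theta(f)^{1-g}\prod_{p\in S}\mathbf H(\Psi_p;\bar\mu_p)(f).
\]
\end{cor}

\begin{proof}
Take $\ga(h_p)=\gn(\Psi_p)+z\,\mathfrak{gl}(n,\C[\![z]\!])$ and $\bE:=\bE^\circ_\bh(K_C(S))$. Let $\mathcal N$ be the direct sum of the bundles on $\cB$ associated with the $\gn(\Psi_p)$. Taking residues gives an exact triangle $\mathcal N^\vee\to\bE^\vee\to\mathbb T$. Thus $\Sym^r\bE^\vee$ is filtered by the complexes $\Sym^a\mathcal N^\vee\otimes\Sym^{r-a}\mathbb T$.

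For $g\ge2$, the stack $T^*\Bun_G$ has the expected dimension~\cite{BD,Gin01}, so each $\Sym^b\mathbb T$ is a sheaf in degree zero. Hence $\Sym\bE^\vee$ is the direct image of $\cO_{\sX^\circ}$, and Theorem~\ref{thm:main} gives the vanishing. To compute the Euler characteristic, push the graded pieces forward to $\Bun_G$, and apply Corollary~\ref{cor:Kato} and~\eqref{eqn:TW}.
\end{proof}

For parabolic ideals with compatible weights, this is the formula of~\cite{AGP}. For general $\Psi_p$, the value of the Euler characteristic is a formal consequence of~\eqref{eqn:TW}. The new assertion is that it counts sections.

\subsection{Other types}

The obstruction outside type $\mathsf A$ comes from curves of genus one, of the kind found in affine Springer fibers by Bernstein and Kazhdan~\cite[Appendix]{KL88}. The tensor models of these curves used below are classical; see~\cite{BH16}.

Let $\g$ be simple, let $\tg$ be its untwisted affine Lie algebra, and let $\Theta$ be a proper subset of the affine simple roots. Let $G_\Theta\supset B_\Theta$ be the corresponding Levi subgroup and its Borel subgroup, both containing the full affine torus. We grade $\tg$ by the coefficients of the simple roots outside $\Theta$, and order the degrees componentwise.

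\begin{lem}\label{lem:obs}
Let $U$ be a sum of graded pieces of $\tg$ of pairwise incomparable positive degrees, spanned by real root vectors. Let $V\subset U$ be a $B_\Theta$-stable subspace. Suppose that the general fiber $\Sigma$ of $G_\Theta\times^{B_\Theta}V\to U$ satisfies $H^1(\Sigma,\cO_\Sigma)\ne0$. Then~\eqref{eqn:V} fails for some root ideal $\Psi$ and some dominant $\la,\mu$ of the same positive level.
\end{lem}

\begin{proof}
Let $\Psi$ consist of the roots of $V$ and all roots whose degree is strictly greater than one of the degrees of $U$. This is a root ideal, and $V$ is a direct summand of the $B_\Theta$-module $\gn(\Psi)$. Generic base change gives $H^1(G_\Theta\times^{B_\Theta}V,\cO)\ne0$. Hence there is an irreducible $G_\Theta$-module $V_\Theta(\beta)$, with $\beta$ in the root lattice, such that
\[
H^1\bigl(B_\Theta,V_\Theta(\beta)\otimes\C[\gn(\Psi)]\bigr)\ne0.
\]
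Put $\mu:=m\sum_{\alpha_i\notin\Theta}\La_i$ and $\la:=\mu+\beta$ for $m\gg0$. Both weights are dominant. The dual parabolic Verma module $\nabla$ of highest weight $\la$ is $\operatorname{Ind}_{B_\Theta}^{\tbB}V_\Theta(\la)$ as a $\tbB$-module. By Shapiro's lemma,
\[
H^1\bigl(\tbB,\nabla\otimes\C_{-\mu}\otimes\C[\gn(\Psi)]\bigr)\ne0.
\]
By~\cite[Corollary~10.4]{Kac}, each weight of $\nabla/L(\la)$ is at most $\la-(\langle\la,\alpha_i^\vee\rangle+1)\alpha_i$ for some $\alpha_i\notin\Theta$. For $m\gg0$, no such weight is at least $\mu$. Replacing $L(\la)$ by $\nabla$ therefore does not change the weight zero part of~\eqref{eqn:CE}.
\end{proof}

\begin{thm}\label{thm:sharp}
If $\g$ has rank at least three and is not of type $\mathsf A$, then~\eqref{eqn:V} fails for some root ideal and some dominant weights of the same positive level.
\end{thm}

\begin{proof}
We apply Lemma~\ref{lem:obs} to the following data, in Bourbaki's numbering. The modules are listed up to duality.
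\[
\begin{array}{l|l|l}
\g&\Theta&U\\\hline
\mathsf B_\ell\ (\ell\ge3)&\{\alpha_0,\alpha_1,\alpha_\ell\}&\C^2\otimes\C^2\otimes\Sym^2\C^2\\
\mathsf D_\ell\ (\ell\ge4)&\{\alpha_0,\alpha_1,\alpha_{\ell-1},\alpha_\ell\}&(\C^2)^{\otimes4}\\
\mathsf E_7&\mathsf A_1^4\subset\mathsf A_7&(\C^2)^{\otimes4}\subset\bigwedge^4\C^8\\
\mathsf F_4&\mathsf A_2\times\mathsf A_2&\C^3\otimes\Sym^2\C^3\\
\mathsf E_6&\mathsf A_2^3&(\C^3)^{\otimes3}\\
\mathsf E_8&\mathsf A_2^3\subset\mathsf A_8&(\C^3)^{\otimes3}\subset\bigwedge^3\C^9\\
\mathsf C_\ell\ (\ell\ge3)&\{\alpha_1,\alpha_2\}&\Sym^2\C^3\oplus(\Sym^2\C^3)^\vee
\end{array}
\]
In types $\mathsf B$ and $\mathsf D$, the space $U$ is the piece of degree $(1,\dots,1)$. In the exceptional types, the subdiagrams $\mathsf A_7$, $\mathsf A_2\times\mathsf A_2$, $\mathsf A_2^3$, and $\mathsf A_8$ are obtained by deleting one node, and $U$ lies in degree one for that node. In type $\mathsf C$, the two summands have the roots $\epsilon_i+\epsilon_j$ and $\delta-\epsilon_i-\epsilon_j$ with $i,j\le3$. Their degrees are incomparable, since only the first involves $\alpha_\ell$ and only the second involves $\alpha_0$.

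In the first six rows, we view $U$ as a space of multilinear forms $T$, symmetric in the last two arguments in types $\mathsf B$ and $\mathsf F_4$. Define $V$ by $T(a,b,c,\cdot)=0$ in the first three rows, and by $T(a,b,\cdot)=0$ in the next three, where $a,b,c$ span the $B_\Theta$-stable lines. For general $T$, consider the curve
\[
\{\det T(a,b,\cdot,\cdot)=0\}\subset\P^1\times\P^1
\qquad\text{or}\qquad
\{\det T(a,\cdot,\cdot)=0\}\subset\P^2,
\]
respectively. It is smooth of bidegree $(2,2)$ or degree $3$, and so has genus one. The bilinear form has corank one along it, and its kernel determines the remaining line. Thus $\Sigma$ is this curve or a bundle of flag varieties over it.

In type $\mathsf C$, an element of $U$ is a pair of a conic and a dual conic. Define $V$ by requiring that the first contain the $B_\Theta$-stable point and the second contain the $B_\Theta$-stable line. For two general conics, $\Sigma$ consists of a point of the first together with a tangent to the second through that point. This is a double cover of $\P^1$ branched at four points.

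In every case $H^1(\Sigma,\cO_\Sigma)\ne0$.
\end{proof}

Together with Corollary~\ref{cor:pos}, this proves Theorem~\ref{fthm:sharp}.

\end{document}
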